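\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}

\begin{document}

\title[Operators preserving zeros in a sector]{Linear operators preserving zeros in a sector, a half-line, or an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30C15. Secondary 26C10, 47B38.}


\begin{abstract}
We classify the linear operators that preserve the class of
polynomials with all zeros in a sector, a double sector, a half-line,
or an interval. Borcea and Br\"and\'en listed these cases of the
P\'olya-Schur problem as open. The main tool is a three-point version
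of the Grace-Walsh-Szeg\H{o} theorem, which we prove by the
de-coupling argument of Lee and Yang as used by Adams and Cardon. As
applications, we characterize the nonnegative matrices that preserve
finite P\'olya frequency sequences, and we obtain a polynomial-time
test for preservers of a half-line. We show that three points cannot
be replaced by two, and we end with some open problems.
\end{abstract}

\maketitle

\section{Introduction}

Many questions about polynomials and entire functions come down to
deciding whether a linear operator keeps zeros inside a prescribed
set. For $K\subset\C$, let $\pi(K)$ be the class of nonzero
polynomials whose zeros all lie in $K$, and let $\pi_n(K)$ consist of
those of degree exactly $n$. Write $\C_n[x]$ for the space of
polynomials of degree at most $n$. We say that a linear operator
$T\colon\C_n[x]\to\C[x]$ \emph{preserves $K$ in degree $n$} if
\begin{equation}\label{eqn:preserve}
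T(\pi_n(K))\subset\pi(K)\cup\{0\}.
\end{equation}
An operator defined on all of $\C[x]$ maps $\pi(K)$ into
$\pi(K)\cup\{0\}$ exactly when~\eqref{eqn:preserve} holds for every
$n$.

The P\'olya-Schur problem is to describe all such operators. It goes
back to Laguerre and to P\'olya and Schur~\cite{PolyaSchur}, and its
history is told in~\cite{CravenCsordas}. Borcea and
Br\"and\'en~\cite{BB} solved it for closed circular domains and their
boundaries. They singled out five remaining cases: open circular
domains, sectors and double sectors, strips, half-lines, and
intervals. Melamud~\cite{Melamud} settled the first of these, and
Br\"and\'en and Chasse~\cite{BrandenChasse} settled the strip. For
half-lines and intervals, Leake~\cite{Leake} characterized a subclass
of the preservers. To our knowledge, no classification has been given
for a sector, a double sector, a half-line, or an interval.

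When $K$ is a half-plane, it is essentially enough to examine the
images of the polynomials $(x-w)^n$. This test is too weak for a
half-line or a narrow sector. We show that it becomes exact once the
test polynomials are allowed three distinct zeros.

To state the result, let $K$ be one of the following closed sets, and
let $r$ be the number beside it:
\begin{center}
\begin{tabular}{ll}
a sector of angle less than $\pi$, a strip, a half-line, or an interval & $r=3$,\\
a sector of angle at least $\pi$ and less than $2\pi$ & $r=2$,\\
a double sector & $r=6$.
\end{tabular}
\end{center}
A double sector is the union of a sector of angle less than $\pi$ and
its reflection through the vertex. Intervals are bounded and have
positive length. We place half-lines and intervals on the real axis.
Let $K^\circ$ be the interior of $K$, taken relative to $\R$ when
$K\subset\R$. Call $T$ \emph{degenerate} if its range has dimension at
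most one and is contained in $\pi(K)\cup\{0\}$. We write $T[f](z)$ for
the value of the polynomial $Tf$ at $z$.

\begin{theorem}\label{theorem:main}
A linear operator $T\colon\C_n[x]\to\C[x]$ preserves $K$ in degree $n$
if and only if either $T$ is degenerate or
\begin{equation}\label{eqn:test}
T\bigl[(x-w_1)^{k_1}\cdots(x-w_r)^{k_r}\bigr](z)\neq0
\end{equation}
for all $z\notin K$, all $w_1,\ldots,w_r\in K^\circ$, and all
nonnegative integers $k_1,\ldots,k_r$ with sum $n$. The same statement
holds with $K^\circ$ in place of $K$ throughout.
\end{theorem}

For strips this is an alternative to the criterion
in~\cite{BrandenChasse}. For real operators, that is, operators taking
real polynomials to real polynomials, a single parameter $w$ suffices.
Put $U_0=(0,\infty)$, and for $0<\theta<\pi/2$ put
$U_\theta=\{w\neq0:|\arg w|<\theta\}$. Define
\begin{equation}\label{eqn:symbols}
G_{ik}(z,w)=T\bigl[x^i(x+w)^k\bigr](z),\qquad i,k\geq0,\quad i+k\leq n.
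\end{equation}
For instance, if $n=2$ and $T$ sends $1,x,x^2$ to $A,B,C$, these
polynomials are
\[
A,\quad B,\quad C,\quad B+wA,\quad C+wB,\quad C+2wB+w^2A.
\]

\begin{theorem}\label{theorem:real}
Let $0\leq\theta<\pi/2$, and let $K$ be the closure of $-U_\theta$ in
$\C$. A real linear operator $T\colon\C_n[x]\to\C[x]$ preserves $K$ in
degree $n$ if and only if either $T$ is degenerate or each $G_{ik}$
vanishes identically or has no zeros with $z\notin K$ and
$w\in U_\theta$.
\end{theorem}

The case $\theta=0$ is the half-line $(-\infty,0]$. The corresponding
statement for an interval is in Example~\ref{example:interval}.

The paper has three more sections. In \S\ref{section:background}, we
recall why the half-plane is special, and we describe the argument of
Lee and Yang on which our method is based. Both theorems are proved in
\S\ref{section:proof}. Applications, examples showing that $r=3$
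cannot be lowered, and some questions are collected in
\S\ref{section:examples}.

\section{A theorem of Borcea and Br\"and\'en and an argument of Lee and Yang}\label{section:background}

For a half-plane, the solution of the P\'olya-Schur problem reads as
follows.

\begin{proposition}[Borcea-Br\"and\'en~\cite{BB}]\label{prop:BB}
Let $K$ be a closed half-plane. A linear operator
$T\colon\C_n[x]\to\C[x]$ preserves $K$ in degree $n$ if and only if
either $T$ is degenerate or $T[(x-w)^n](z)\neq0$ for all $z\notin K$
and $w\in K^\circ$.
\end{proposition}

To see where this comes from, give each zero its own variable:
\begin{equation}\label{eqn:Pz}
P_z(w_1,\ldots,w_n)=T\bigl[(x-w_1)\cdots(x-w_n)\bigr](z).
\end{equation}
The polynomial $P_z$ is symmetric and \emph{multiaffine}, meaning that
it has degree at most one in each variable. We need to know that it has
no zeros in $(K^\circ)^n$ when $z\notin K$. In a half-plane, the
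following classical theorem reduces this question to the diagonal.

\begin{proposition}[Grace-Walsh-Szeg\H{o}, see {\cite[\S3.4]{RahmanSchmeisser}}]\label{prop:GWS}
Let $H$ be an open half-plane. If a symmetric multiaffine polynomial
has a zero in $H^n$, then it has a zero $(w,\ldots,w)$ with $w\in H$.
\end{proposition}

A set that is a union of two half-planes can be handled by applying
this proposition twice. A convex sector is an intersection of
half-planes, and there the conclusion can fail. A different way of
simplifying a zero is needed.

We take it from the proof of the circle theorem of Lee and
Yang~\cite[Appendix~II]{LeeYang}, in the form used by Adams and
Cardon~\cite[\S3]{AdamsCardon} to study sums of products of
Hermite-Biehler functions. Adams and Cardon attach a multiaffine
polynomial to such a sum and suppose that it has a zero in a forbidden
region. With all but two variables frozen, the remaining two are
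related by a fractional linear transformation. They can therefore be
moved together, inside the zero set, until one of them reaches the unit
circle. After enough of these moves the zero is simple enough to be
excluded by a lemma of P\'olya.

We make the same moves in a region with two corners. Because $P_z$ is
symmetric, the fractional linear transformation is now an involution.
We first shrink the region as far as possible without losing all the
zeros. The involution then either carries a variable into a corner or
merges two variables at one of its fixed points. At the end, only the
two corners and one further value remain.

On an interval, this outcome has a precedent in a theorem of
Hoeffding~\cite{Hoeffding}, which extends work of Chebyshev. For a sum
of independent Bernoulli variables with given mean, the extreme values
of an expectation are attained when the success probabilities take at
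most one value other than $0$ and $1$. Related bounds on the number of
distinct coordinates, for the real line and for half-planes, appear in
\cite{RienerSchabert} and~\cite{DebusRienerSchabert}.

\section{Proofs of Theorems~\ref{theorem:main} and~\ref{theorem:real}}\label{section:proof}

We regard the zeros of a multiaffine polynomial $P$ as points of
$\Chat^n$, where $\Chat=\C\cup\{\infty\}$. Setting a variable equal to
$\infty$ means taking the coefficient of that variable. The function
$|P(w)|/\prod_\ell(1+|w_\ell|)$ extends continuously to $\Chat^n$, so
the zero set is compact. If one fractional linear transformation is
substituted in every variable and denominators are cleared, then a
symmetric multiaffine polynomial remains symmetric and multiaffine, and
its zero set is transformed accordingly.

For $0\leq\theta<\pi/2$, let $S_\theta$ be the closure of $U_\theta$ in
$\Chat$, and let $S_\theta^\times=S_\theta\setminus\{0,\infty\}$. A
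\emph{lens} $L$ is the image of some $S_\theta$ under a fractional
linear transformation. Its \emph{vertices} are the images of $0$ and
$\infty$, and $L^\circ$ denotes the image of $U_\theta$. Open sectors
of angle less than $\pi$, open half-lines, and open intervals all have
the form $L^\circ$.

Our substitute for Proposition~\ref{prop:GWS} is the following.

\begin{proposition}\label{prop:three}
Let $U$ be an open strip, or let $U=L^\circ$ for a lens $L$. If a
symmetric multiaffine polynomial $P$ has a zero in $U^n$, then it has a
zero in $U^n$ with at most three distinct coordinates.
\end{proposition}

\begin{proof}
Every finite subset of $U$ lies in a lens contained in $U$. For a
strip, use the intersection of two large closed discs. For
$U=U_\theta$, use the image of $S_\varphi$ under
$w\mapsto(w+\varepsilon)/(1+\varepsilon w)$, where $\varepsilon>0$ is
small and $\varphi$ is slightly less than $\theta$ (or $\varphi=0$ if
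$\theta=0$). This image lies in $S_\varphi^\times$. After a change of
variable, it is therefore enough to show that if $P$ has a zero in
$S_\theta^n$, then it has one there with at most three distinct
coordinates.

The intervals $[0,b]$, $0\leq b\leq\infty$, and the sectors
$S_\varphi$, $0\leq\varphi\leq\theta$, form a chain of compact sets
that is closed under intersections. By compactness, the chain has a
smallest member $M$ such that $P$ has a zero in $M^n$. If $M=\{0\}$, we
are done. Otherwise $M$ is a lens. Any finite subset of $M^\circ$ lies
in a smaller member of the chain, so $P$ has no zeros in
$(M^\circ)^n$. Apply Lemma~\ref{lemma:decoupling} below, with $Z$ the
set of all zeros in $M^n$. We obtain a zero whose coordinates take at
most one value besides the two vertices of $M$.
\end{proof}

The lemma just used contains the de-coupling argument. We state it in a
form that will also serve for Theorem~\ref{theorem:real}.

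\begin{lemma}\label{lemma:decoupling}
Let $L$ be a lens, and let $P$ be a limit of symmetric multiaffine
polynomials $P_\nu$ that have no zeros in $(L^\circ)^n$. Let $Z$ be a
nonempty subset of $\{w\in L^n:P(w)=0\}$ that is open and closed in
this set. Then $Z$ contains a point whose coordinates, apart from those
that are vertices of $L$, are all equal.
\end{lemma}

\begin{proof}
We may take $L=S_\theta$. Call a coordinate \emph{free} if it is
neither $0$ nor $\infty$. Call a point of $Z$ \emph{minimal} if no
point of $Z$ has fewer free coordinates. Note that a path of zeros in
$L^n$ that starts in $Z$ stays in $Z$. We first prove the following
claim.
\begin{quote}
Any two distinct free coordinates of a minimal point lie on the same
one of the rays $\arg w=\pm\theta$. If both are replaced by a suitable
point $p$ strictly between them, the resulting point is again in $Z$.
\end{quote}
Let the two coordinates be $w_1\neq w_2$, and put
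\[
Q(s,t)=P(s,t,w_3,\ldots,w_n)=A+B(s+t)+Cst.
\]
Approximate $w_3,\ldots,w_n$ by points of $L^\circ$, substitute these
in $P_\nu$, and divide by those that tend to $\infty$. This exhibits
$Q$ as a limit of symmetric multiaffine polynomials $Q_\nu$ with no
zeros in $(L^\circ)^2$.

Suppose that $B^2=AC$. Then $Q(s,t)=h(s)h(t)$ for a polynomial $h$ of
degree at most one, and $h$ vanishes at $w_1$ or $w_2$. The other of
the two coordinates can be moved radially to $0$ without leaving the
zero set. This contradicts minimality.

Hence $B^2\neq AC$, and the zero set of $Q$ is the graph of the
involution
\[
\iota(s)=-\frac{A+Bs}{B+Cs},
\]
which exchanges $w_1$ and $w_2$. For large $\nu$, the zero set of
$Q_\nu$ is the graph of an involution $\iota_\nu$, and
\begin{equation}\label{eqn:disjoint}
\iota_\nu\to\iota,\qquad \iota_\nu(L^\circ)\cap L^\circ=\varnothing.
\end{equation}
We will show that $w_1$ and $w_2$ lie on the same ray
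$\arg w=\pm\theta$, and that $\iota$ maps the extended line $\Gamma$
containing this ray onto itself.

If $\theta=0$, then $\Gamma=\R\cup\{\infty\}$, and the circles $\Gamma$
and $\iota(\Gamma)$ share the two points $w_1,w_2$. If they were
different, they would cross transversally at $w_1$. Then
$\iota_\nu(L^\circ)$ would meet $L^\circ$ near $w_1$ for large $\nu$,
contrary to~\eqref{eqn:disjoint}. So $\iota(\Gamma)=\Gamma$.

If $\theta>0$, then $L^\circ$ is open, and~\eqref{eqn:disjoint} gives
$\iota(L^\circ)\cap L^\circ=\varnothing$. Since $L^\circ$ is dense in
$L$, both $w_1$ and $w_2$ lie on the boundary of $L$. For $j=1,2$, let
$D_j\subset\Chat$ be the closed half-plane that contains $L$ and is
bounded by the line through $0$ and $w_j$. Near $w_1$, the set $L$
coincides with $D_1$, and $\iota(L)$ coincides with $\iota(D_2)$. Thus
$D_1$ and $\iota(D_2)$ are closed discs on the sphere, both have $w_1$
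on their boundary, and their interiors are disjoint near $w_1$. Sending
$w_1$ to $\infty$ turns them into two half-planes whose interiors have
bounded, and therefore empty, intersection. It follows that $D_1$ and
$\iota(D_2)$ either meet only at $w_1$ or have the same boundary
circle. But
\[
w_2\in L\cap\iota(L)\subset D_1\cap\iota(D_2),
\]
so the second alternative holds. In particular, $w_2$ lies on the
boundary of $D_1$, and hence on the same ray as $w_1$. Therefore
$D_2=D_1$ and $\iota(\Gamma)=\Gamma$.

Now let $s$ move along the ray from $w_1$ toward $0$, and let
$t=\iota(s)$. The pair $(s,t)$ stays on the ray until one of its
members reaches a vertex. At that moment we have a point of $Z$ with
fewer free coordinates, which is impossible. In fact this shows more
than is needed: it already contradicts minimality. Thus a minimal point
has no two distinct free coordinates, so the claim holds vacuously, and
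every minimal point has the property asserted in the lemma.
\end{proof}

We apply Proposition~\ref{prop:three} to the
polynomial~\eqref{eqn:Pz}. This gives the sufficiency half of
Theorem~\ref{theorem:main}.

\begin{lemma}\label{lemma:sufficient}
Let $K$ and $r$ be as in Theorem~\ref{theorem:main}, and fix $z\in\C$.
If~\eqref{eqn:test} holds for all $w_1,\ldots,w_r\in K^\circ$ and all
$k_1,\ldots,k_r$, then $T[f](z)\neq0$ for every $f\in\pi_n(K^\circ)$.
\end{lemma}

\begin{proof}
Suppose that $P_z$ has a zero in $(K^\circ)^n$. We need one with at
most $r$ distinct coordinates. When $r=3$, this is
Proposition~\ref{prop:three}. For a double sector, divide the
coordinates into two groups according to the component of $K^\circ$ in
which they lie. Apply Proposition~\ref{prop:three} to each group in
turn, keeping the other group fixed. For a sector of angle at least
$\pi$, the set $K^\circ$ is a union of two open half-planes, and we
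argue in the same way with Proposition~\ref{prop:GWS}.
\end{proof}

For necessity, we must deal with the possibility
in~\eqref{eqn:preserve} that $Tf=0$. The perturbation that begins the
next proof is the one used in~\cite{BB}.

\begin{lemma}\label{lemma:kernel}
Let $K$ be as in Theorem~\ref{theorem:main}. Suppose that $T$ has rank
at least two and maps $\pi_n(K^\circ)$ into $\pi(K)\cup\{0\}$. Then
$Tf\neq0$ for every $f\in\pi_n(K^\circ)$.
\end{lemma}

\begin{proof}
Suppose first that $K\not\subset\R$, so that $\pi_n(K^\circ)$ is open
in $\C_n[x]$. Fix $z_0\notin K$. If $Tf=0$ for some
$f\in\pi_n(K^\circ)$, then for every $g\in\C_n[x]$ and small
$\varepsilon>0$,
\[
Tg=\varepsilon^{-1}T(f+\varepsilon g)\in\pi(K)\cup\{0\}.
\]
Evaluation at $z_0$ is then injective on the range of $T$, so $T$ has
rank at most one. This is a contradiction.

Now let $K\subset\R$, and fix a real $z_0\notin K$. Let $\mathcal O$ be
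the set of real polynomials of degree $n$ with $n$ distinct zeros in
$K^\circ$. It is open in the space $\R_n[x]$ of real polynomials of
degree at most $n$. Write $T=T_1+iT_2$ with $T_1,T_2$ real. For
$f\in\mathcal O$, the polynomial $Tf$ is a multiple of a real
polynomial, so $T_1f$ and $T_2f$ are linearly dependent. This is an
algebraic condition, so it holds for all $f\in\R_n[x]$. Two linear maps
with this property are either proportional or have their ranges in a
common line. As $T$ has rank at least two, it is a constant multiple of
a real operator. We may thus assume that $T$ is real.

The argument of the first paragraph, with $g$ real, shows that
$Tf\neq0$ for $f\in\mathcal O$. So the real polynomial $P_{z_0}$ has no
zeros on the connected set $\{w\in(K^\circ)^n:w_1<\cdots<w_n\}$. By
symmetry and continuity, we may assume that $P_{z_0}\geq0$ on
$(K^\circ)^n$. A multiaffine polynomial is harmonic, so the minimum
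principle gives $P_{z_0}>0$ on $(K^\circ)^n$. Hence $Tf\neq0$ for all
$f\in\pi_n(K^\circ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $V$ be $K$ or $K^\circ$. Suppose that $T$ preserves $V$ in degree
$n$. If $T$ has rank at most one, then it is degenerate, because
$\pi_n(V)$ spans $\C_n[x]$. Otherwise Lemma~\ref{lemma:kernel} shows
that $T$ maps $\pi_n(K^\circ)$ into $\pi(V)$, which
gives~\eqref{eqn:test} for all $z\notin V$.

Conversely, a degenerate operator preserves $V$. If~\eqref{eqn:test}
holds for all $z\notin V$, then $T$ maps $\pi_n(K^\circ)$ into $\pi(V)$
by Lemma~\ref{lemma:sufficient}. This finishes the case $V=K^\circ$.
When $V=K$, each member of $\pi_n(K)$ is a limit of members of
$\pi_n(K^\circ)$, and Hurwitz's theorem gives~\eqref{eqn:preserve}.
\end{proof}

To prove Theorem~\ref{theorem:real}, we place two of the three points
at $0$ and $\infty$. Some care is needed, because $T$ may annihilate
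some of the monomials. Let $e_m$ denote the $m$th elementary symmetric
polynomial, and write
\[
R_z(w)=T\bigl[(x+w_1)\cdots(x+w_n)\bigr](z)=\sum_{m=0}^n c_m(z)e_m(w),
\qquad c_m=T[x^{n-m}].
\]

\begin{proposition}\label{prop:symbols}
Let $0\leq\theta<\pi/2$, let $\Omega\subset\C$ be a connected open set
that meets $\R$, and let $T\neq0$ be a real linear operator on
$\C_n[x]$. The following are equivalent.
\begin{enumerate}
\item[(i)] $R_z(w)\neq0$ for all $z\in\Omega$ and $w\in U_\theta^n$.
\item[(ii)] Each $G_{ik}$ vanishes identically or has no zeros in
$\Omega\times U_\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a real point $z_0\in\Omega$. Assume (i). As $\varepsilon\to0^+$,
\[
T\bigl[(x+\varepsilon)^i(1+\varepsilon x)^{n-i-k}(x+w)^k\bigr](z)\to G_{ik}(z,w),
\]
and the left side has no zeros in $\Omega\times U_\theta$. For
$\theta>0$, statement (ii) follows from Hurwitz's theorem. For
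$\theta=0$, Hurwitz's theorem shows that for each $w>0$ the polynomial
$G_{ik}(\cdot,w)$ is zero or has no zeros in $\Omega$. Taking $k=0$
gives the same conclusion for each $c_m$. Moreover, $R_{z_0}$ has
constant sign on $(0,\infty)^n$, so the nonzero numbers $c_m(z_0)$ all
have that sign. If $G_{ik}(\cdot,w)=0$ for one $w>0$, it follows that
every $c_m$ occurring in $G_{ik}$ vanishes at $z_0$, and hence vanishes
identically. This proves (ii).

We prove that (ii) implies (i) by induction on $n$, the case $n=0$
being clear. Let $E$ be the nonempty set of indices $m$ with
$c_m\neq0$. By (ii) with $k=0$, these $c_m$ have no zeros in $\Omega$.
If $\alpha<\beta$ are consecutive elements of $E$, then
\begin{equation}\label{eqn:gap}
c_\alpha(z)+c_\beta(z)t^{\beta-\alpha}=G_{n-\beta,\beta-\alpha}(z,t)\neq0
\qquad(z\in\Omega,\ t\in U_\theta).
\end{equation}
Also, the polynomials $(x+t)^n$ span $\C_n[x]$, so $G_{0n}$ is not
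identically zero. Therefore
\begin{equation}\label{eqn:diagonal}
R_z(t,\ldots,t)=G_{0n}(z,t)\neq0\qquad(z\in\Omega,\ t\in U_\theta).
\end{equation}

\emph{Step 1: zeros do not escape to the vertices.} Let $\varphi=0$ or
$0<\varphi<\theta$, so that $S_\varphi^\times\subset U_\theta$. Suppose
that $z_\nu\to z\in\Omega$, that $w^\nu\in(S_\varphi^\times)^n$ is a
zero of $R_{z_\nu}$, and that $w^\nu\to w$ in $\Chat^n$. Then $w$ is a
zero of $R_z$. We claim that $w\in(S_\varphi^\times)^n$.

Suppose instead that $w$ has $i$ coordinates equal to $0$ and $j$
coordinates equal to $\infty$, with $i+j\geq1$. The operator
$f\mapsto T[x^if]$ on $\C_{n-i-j}[x]$ satisfies (ii). It fails (i), as
we see by evaluating at $z$ and at the remaining coordinates of $w$. By
the induction hypothesis, it is the zero operator. In other words, $E$
contains no index $m$ with $j\leq m\leq n-i$.

Let $\alpha$ be the largest element of $E$ below $j$, and let $\beta$
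be the smallest element of $E$ above $n-i$. At least one of them
exists. By Lemma~\ref{lemma:ratios} below,
$e_m(w^\nu)/e_\alpha(w^\nu)\to0$ for $m<\alpha$, and
$e_m(w^\nu)/e_\beta(w^\nu)\to0$ for $m>\beta$. Hence
\[
0=R_{z_\nu}(w^\nu)=c_\alpha(z)e_\alpha(w^\nu)\bigl(1+o(1)\bigr)
+c_\beta(z)e_\beta(w^\nu)\bigl(1+o(1)\bigr),
\]
where a term is omitted if its index does not exist. With only one term
this is impossible. So both indices exist, and
$e_\beta(w^\nu)/e_\alpha(w^\nu)\to-c_\alpha(z)/c_\beta(z)$. By the same
lemma, this quotient is a product of $\beta-\alpha$ points of
$S_\varphi^\times$, so it equals $t_\nu^{\beta-\alpha}$ for some
$t_\nu\in S_\varphi^\times$. A limit point $t$ of the sequence $t_\nu$
lies in $S_\varphi^\times$ and violates~\eqref{eqn:gap}. The claim is
proved.

\emph{Step 2: the positive axis.} Let $\Omega'$ be the set of
$z\in\Omega$ for which $R_z$ has a zero in $(0,\infty)^n$. By Step 1,
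$\Omega'$ is closed in $\Omega$. By~\eqref{eqn:gap}, the real numbers
$c_m(z_0)$, $m\in E$, all have the same sign, so $z_0\notin\Omega'$.
Suppose that $\Omega'$ is nonempty. Since $\Omega$ is connected, some
$z\in\Omega'$ is a limit of points $z_\nu\in\Omega\setminus\Omega'$.
Let $Z$ be the set of zeros of $R_z$ in $(0,\infty)^n$. It is open in
the set of zeros in $S_0^n$, and it is closed by Step 1.
Lemma~\ref{lemma:decoupling}, with $L=S_0$ and $P_\nu=R_{z_\nu}$, gives
a point of $Z$ with all coordinates equal. This
contradicts~\eqref{eqn:diagonal}. So $\Omega'$ is empty, and we are
done if $\theta=0$.

\emph{Step 3: the sector.} Let $\theta>0$, and suppose that $R_z$ has a
zero in $U_\theta^n$ for some $z\in\Omega$. By Step 1, there is a least
$\varphi<\theta$ such that the set $Z$ of zeros of $R_z$ in
$(S_\varphi^\times)^n$ is nonempty. By Step 2, $\varphi>0$, and by the
choice of $\varphi$ there are no zeros in $U_\varphi^n$. As before, $Z$
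is open and closed in the set of zeros in $S_\varphi^n$.
Lemma~\ref{lemma:decoupling}, with $L=S_\varphi$ and $P_\nu=R_z$, again
contradicts~\eqref{eqn:diagonal}.
\end{proof}

It remains to supply the estimate for elementary symmetric polynomials
that was needed in Step 1.

\begin{lemma}\label{lemma:ratios}
Let $0\leq\varphi<\pi/2$, $w\in(S_\varphi^\times)^n$, and
$1\leq m\leq n$. Then $\rho_m=e_m(w)/e_{m-1}(w)$ is defined and lies in
$S_\varphi^\times$. The ratio of $|\rho_m|$ to the $m$th largest of
$|w_1|,\ldots,|w_n|$ lies between two positive constants that depend
only on $n$ and $\varphi$.
\end{lemma}

\begin{proof}
Let $H$ be an open half-plane with $0$ on its boundary. By
Proposition~\ref{prop:GWS}, the polynomial $e_m$ in any number
$N\geq m$ of variables has no zeros in $H^N$. In particular, $\rho_m$
is finite and nonzero. Since $e_m(w_1,\ldots,w_n,-\rho_m)=0$, we have
$-\rho_m\notin H$ whenever $H\supset S_\varphi^\times$. Therefore
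$\rho_m\in S_\varphi^\times$.

Write $w=a+ib$ with $a,b\in\R^n$. The coordinates of $a$ are positive,
so the polynomial $\tau\mapsto e_m(\tau a+b)$ has only real zeros, by
the first paragraph. Its leading coefficient is $e_m(a)$. Evaluating it
at $\tau=-i$ gives the standard bound $|e_m(w)|\geq e_m(a)$. Thus
\[
(\cos\varphi)^m e_m(|w_1|,\ldots,|w_n|)\leq|e_m(w)|\leq e_m(|w_1|,\ldots,|w_n|).
\]
So $|e_m(w)|$ is comparable to the product of the $m$ largest moduli,
and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:real}]
Take $\Omega=\C\setminus K$, and suppose that $T$ is not degenerate. If
$T$ preserves $K$ in degree $n$, then it has rank at least two, and
Lemma~\ref{lemma:kernel} gives statement (i) of
Proposition~\ref{prop:symbols}. Conversely, (i)
implies~\eqref{eqn:preserve} by Hurwitz's theorem. The theorem follows
from the equivalence of (i) and (ii).
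\end{proof}

\section{Applications, Examples, and Questions}\label{section:examples}

We give several consequences of the two theorems, followed by some
problems that they leave open.

\begin{example}[Intervals]\label{example:interval}
Let $K=[a,b]$, and let $T$ be real. By the proof of
Lemma~\ref{lemma:kernel}, every nondegenerate preserver of $K$ is a
constant multiple of a real one. Apply Proposition~\ref{prop:symbols},
with $\theta=0$ and $\Omega=\C\setminus K$, to the operator
\[
f\mapsto T\Bigl[(x-b)^nf\Bigl(\frac{x-a}{x-b}\Bigr)\Bigr].
\]
As in the last proof, we find that $T$ preserves $[a,b]$ in degree $n$
if and only if either $T$ is degenerate or each of the polynomials
\[
T\bigl[(x-a)^i(x-b)^j(x-w)^k\bigr](z),\qquad i+j+k=n,
\]
vanishes identically or has no zeros with $a<w<b$ and $z\notin[a,b]$.
\end{example}

\begin{example}[P\'olya frequency sequences]\label{example:PF}
A finite sequence of nonnegative numbers is a P\'olya frequency
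sequence if and only if its generating polynomial has only real
zeros~\cite{ASW}. Linear transformations that preserve this property
are widely used in combinatorics~\cite{Brenti}. Let $T$ be an operator
on $\R[x]$ whose matrix in the monomial basis has nonnegative entries.
Then $T$ preserves finite P\'olya frequency sequences if and only if
\[
T\bigl[x^i(x+w)^k\bigr]\in\pi(\R)\cup\{0\}\qquad\text{for all $i,k\geq0$ and $w>0$}.
\]
Indeed, by nonnegativity, these polynomials have no positive zeros, and
one that is zero for a single $w>0$ is zero for all $w$. So
Theorem~\ref{theorem:real} applies with $\theta=0$.

For a familiar illustration, let $T[\sum f_jx^j]=\sum f_{2j}x^j$. Then
\[
2\,T\bigl[x^i(x+w)^k\bigr](y^2)=y^i\bigl((w+y)^k+(-1)^i(w-y)^k\bigr).
\]
Unless the right side is identically zero, its zeros satisfy
$|w+y|=|w-y|$, so that $y^2\leq0$. Hence $T$ preserves $(-\infty,0]$.
It does not preserve $\R$, since it maps $(x+1)^2(x-2)^2$ to
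$x^2-3x+4$. Preservers of a half-line therefore cannot all be found
among the preservers of the line classified in~\cite{BB}.
\end{example}

\begin{example}[Three points are needed]\label{example:sharp}
For $f=f_0+f_1x+f_2x^2+f_3x^3$, define
\[
Tf=f_1+b(f)x+f_2x^2,\qquad b(f)=16(f_0+f_3)+\tfrac45(f_1+f_2).
\]
Let $f=(x+s)^2(x+t)$ with $s,t>0$. Then $s/2\leq f_1/f_2\leq2s$. If
$s\geq8$ or $s\leq1/8$, one of $f_1,f_2$ is at least four times the
other, so $2\sqrt{f_1f_2}\leq\frac45(f_1+f_2)$. If $1/8\leq s\leq8$,
then
\[
f_1+f_2=s^2+2s+(2s+1)t\leq80(1+s^2t)=80(f_0+f_3),
\]
so $b(f)\geq f_1+f_2$. In all cases $b(f)\geq2\sqrt{f_1f_2}$, and $Tf$
has only negative zeros. However, $x+x^2$ is a limit of cubics with
negative zeros, and $T[x+x^2]=1+\frac85x+x^2$ has nonreal zeros. Thus
Theorem~\ref{theorem:main} is false for $K=(-\infty,0]$ with $r=2$.

The same is true for all sufficiently narrow sectors. In three
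variables, let
\[
P=e_2-e_1+i(5+5e_3-e_1).
\]
Then $P(u,1/u,1)=0$ when $u+1/u=9$. For finite $s,t\geq0$, the real
part of $P(s,s,t)$ vanishes only if $s=t=0$ or $1/2<s\leq2$, and in
these cases the imaginary part is positive. We also have
$P(s,s,\infty)=2s-1+i(5s^2-1)$ and $P(\infty,\infty,t)=1+5it$, and
$P(\infty,\infty,\infty)=5i$. By compactness, $|P(s,s,t)|$ is bounded
below by a positive constant for $s,t\in U_\theta$, provided that
$\theta>0$ is small. Define $T$ on $\C_3[x]$ by
\[
T\bigl[(x+w_1)(x+w_2)(x+w_3)\bigr](z)=(z+1)P(w)+\varepsilon,
\]
with $\varepsilon>0$ small. For $w=(s,s,t)$, the zero of this
polynomial is close to $-1$, and so lies in $-U_\theta$. But $P$ takes
the value $-\varepsilon/2$ near $(u,1/u,1)$, and there the zero is
$z=1$.
\end{example}

\begin{example}[Polygons]
Let $K$ be a closed bounded polygon. Near a point of a side, $K^\circ$
is covered by one set $L^\circ\subset K^\circ$, where $L$ is a lens
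with an edge along that side. Near a corner, it is covered by a finite
fan of such sets, each with a vertex at the corner. By compactness,
$K^\circ$ is a union of finitely many sets $L^\circ$, say $p$ of them.
The proof of Theorem~\ref{theorem:main} then applies to $K$, with
$r=3p$ for every degree $n$.
\end{example}

\begin{example}[Testing an operator]
Raghavendra, Ryder, and Srivastava~\cite{RRS} showed that one can
decide in polynomial time whether an operator preserves real zeros. The
same now holds for a half-line. Let $T$ be given by a rational matrix.
Apart from the degenerate case, Theorem~\ref{theorem:real} reduces the
question to $(n+1)(n+2)/2$ systems of polynomial equations and
inequalities in three real variables, namely $w$ and the real and
imaginary parts of $z$. Solvability of such systems in a fixed number
of variables can be decided in polynomial time~\cite{BPR}.
\end{example}

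The following questions are not answered by our methods.

\begin{problem}
As in~\cite{BB}, the class $\pi(K)$ consists of polynomials with
complex coefficients. Classify the real operators that preserve the
smaller class of real polynomials with zeros in a sector symmetric
about the real axis. The moves in Lemma~\ref{lemma:decoupling} do not
keep the zeros in conjugate pairs.
\end{problem}

\begin{problem}
For a half-plane, Borcea and Br\"and\'en also express the conditions
for all degrees at once in terms of the single series $T[e^{wx}]$. Is
there a comparable form of Theorem~\ref{theorem:real}?
\end{problem}

\begin{problem}
For which sets $K$ does Theorem~\ref{theorem:main} hold with some $r$
independent of $n$? Does it hold for the region bounded by an ellipse?
What is the least value of $r$ for a double sector?
\end{problem}

\end{document}
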